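\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\hor}{\mathfrak v}
\newcommand{\abn}{\mathrm{Abn}}
\newcommand{\gr}{\mathrm{Gr}}
\newcommand{\bw}{{\textstyle\bigwedge^2}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[The Sard problem in step 2]{The Sard problem in step 2: exact codimension, almost critical values and a counterexample}
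\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boarotto, Nalon and Vittone proved that the abnormal set of a step 2 Carnot group has codimension at least $2\tilde k+1$, where $2\tilde k$ is the least rank of a non-zero structure matrix, and they showed that the inequality can be strict. We give the exact codimension for every such group. For a generic group it equals $2\tilde k+1$, unless the abnormal set is a point. We also make the bound quantitative: the $\varepsilon$-critical values of the endpoint map on the unit ball of $L^1$ have volume $O(\varepsilon^{2\tilde k+1})$. Finally, we show that step 2 alone gives no bound, by constructing a left-invariant distribution of step 2 on a nilpotent Lie group whose abnormal set has full measure.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{Sard problem} of sub-Riemannian geometry concerns the size of the \emph{abnormal set}, which consists of the critical values of the endpoint map; see \cite[Section 10.2]{Montgomery} and Section~\ref{sec_prelim}. This set is known to be negligible in Carnot groups of step 2 \cite{AGL,LDMOPV} and in several other Lie groups \cite{BNV,BV,LLNPR}. On the other hand, Lerario, Rizzi and Tiberio \cite{LRT2} recently found a smooth distribution for which it is the whole manifold, and Wang and Zelenko \cite{WZ} found an equiregular one. Both examples have step 5 and neither is analytic. This paper is about step 2.

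Let $V=\R^r$. We regard $\bw V$ as the space of skew-symmetric matrices, with $x\wedge y=xy^T-yx^T$ and $\langle\omega,\eta\rangle=\frac12\tr(\omega^T\eta)$. By $\rank(\omega)$ we mean the rank as a 2-vector, which is half the rank as a matrix. In exponential coordinates, every Carnot group of step 2 and rank $r$ has the form
\begin{equation}\label{eq_G}
\G=V\oplus L,\qquad [x,y]=\pi(x\wedge y)\quad\text{for }x,y\in V,
\end{equation}
where $L\le\bw V$ is a non-zero subspace and $\pi$ is the orthogonal projection onto $L$. Answering a question from \cite{OV}, Boarotto, Nalon and Vittone \cite[Theorem 1.1]{BNV} proved that
\begin{equation}\label{eq_BNV}
\codim\abn_\G\ge2\tilde k+1,\qquad\tilde k:=\min\{\rank(\omega)\mid\omega\in L\setminus\{0\}\}.
\end{equation}
They also gave two groups for which \eqref{eq_BNV} is strict.

Our first result replaces \eqref{eq_BNV} with an equality. For $\omega\in L\setminus\{0\}$ put
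\begin{align*}
K_\omega&:=\ker\omega,\qquad T_\omega:=\{\eta\in L\mid\langle\eta x,y\rangle=0\text{ for all }x,y\in K_\omega\},\\
S_\omega&:=\{\eta\in L\mid\rank(\eta)=\rank(\omega),\ \dim T_\eta=\dim T_\omega\}.
\end{align*}
We call $\omega$ \emph{regular} if the semi-algebraic cone $S_\omega$ is a smooth submanifold near $\omega$, and we then write $\Sigma_\omega$ for its tangent space at $\omega$. Let $\omega^+$ be the matrix that inverts $\omega$ on $K_\omega^\perp$ and vanishes on $K_\omega$. For $x\in K_\omega$ and $z\in\bw K_\omega$ set
\[
D(\omega,x,z):=\{\eta\in\Sigma_\omega\mid\eta x=0\text{ and }\tr(\eta'\omega^+\eta z)=0\text{ for all }\eta'\in T_\omega\}.
\]
The \emph{excess} and the \emph{defect} of a regular $\omega$ are
\[
\exc(\omega):=\dim T_\omega-\dim\Sigma_\omega,\qquad\dft(\omega):=\min_{x,z}\dim D(\omega,x,z).
\]

\begin{theorem}\label{thm_exact}
Let $\G$ be as in \eqref{eq_G}. Then $\exc(\omega)\ge0$ and $\dft(\omega)\ge1$ for every regular $\omega$, and
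\[
\codim\abn_\G=\min\{2\rank(\omega)+\exc(\omega)+\dft(\omega)\mid\omega\in L\setminus\{0\}\text{ regular}\}.
\]
In particular, equality holds in \eqref{eq_BNV} if and only if some regular $\omega$ of rank $\tilde k$ has excess $0$ and defect $1$.
\end{theorem}

The two groups of \cite{BNV} are accounted for by the defect and by the excess, respectively (Examples~\ref{ex_met} and~\ref{ex_double}). For each $\tilde k$, every codimension allowed by \eqref{eq_BNV} occurs (Example~\ref{ex_star}). For generic groups the formula can be evaluated completely. Recall that $\G$ is a \emph{M\'etivier group} if $2\tilde k=r$; in this case $\abn_\G=\{0\}$.

\begin{theorem}\label{thm_generic}
Let $r\ge2$ and $1\le m\le\binom r2$. For all $L$ outside a semi-algebraic subset of positive codimension of the Grassmannian $\gr(m,\bw V)$, either $\G$ is a M\'etivier group or $\codim\abn_\G=2\tilde k+1$.
\end{theorem}

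Our second main result extends \eqref{eq_BNV} from critical to almost critical values. We say that a control $u\in L^1([0,1],V)$ is \emph{$\varepsilon$-singular} if the endpoint map $F$ satisfies $\|\lambda\circ d_uF\|\le\varepsilon$ for some unit covector $\lambda$ on $V\oplus L$, and we define
\[
\abn_\G^\varepsilon:=\{F(u)\mid\|u\|_{L^1}\le1,\ u\text{ is $\varepsilon$-singular}\}.
\]
Let $l:=\lfloor r/2\rfloor$. Each $\omega\in\bw V$ is orthogonally conjugate to $\sum_{i=1}^l\sigma_i(\omega)\,e_{2i-1}\wedge e_{2i}$, with $\sigma_1(\omega)\ge\dots\ge\sigma_l(\omega)\ge0$. Put $\delta_i:=\min\{\sigma_i(\omega)\mid\omega\in L,\ |\omega|=1\}$. Then $\delta_i>0$ exactly when $i\le\tilde k$, and $\delta_1\ge l^{-1/2}$. We write $\vol$ for Lebesgue outer measure.

\begin{theorem}\label{thm_quant}
There is a constant $C(r)$, depending only on $r$, such that for every $\G$ as in \eqref{eq_G} and every $0<\varepsilon\le1$
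\begin{equation}\label{eq_quant}
\vol(\abn^\varepsilon_\G)\le C(r)\,\varepsilon\prod_{i=1}^l\Big(\frac{\varepsilon}{\varepsilon+\delta_i}\Big)^2.
\end{equation}
Moreover, there are $c_\G,C_\G>0$ such that
\begin{equation}\label{eq_twosided}
c_\G\,\varepsilon^{\codim\abn_\G}\le\vol(\abn_\G^\varepsilon)\le C_\G\,\varepsilon^{2\tilde k+1}.
\end{equation}
\end{theorem}

Letting $\varepsilon\to0$ in \eqref{eq_twosided} one recovers \eqref{eq_BNV}, while \eqref{eq_quant} gives a bound of order $\varepsilon^3$ that is uniform over all groups of rank $r$. By Theorem~\ref{thm_generic}, the exponent $2\tilde k+1$ is the exact one for generic non-M\'etivier groups. The upper bound is not a tube estimate for $\abn_\G$: in Example~\ref{ex_double} the codimension is 4, but the volume has order $\varepsilon^3$. We do not determine the exact exponent for all groups in which \eqref{eq_BNV} is strict.

Estimates of this kind in finite dimension, and the use of semi-algebraic geometry to prove them, go back to Yomdin \cite{Yomdin}. His method was applied to endpoint maps in \cite{LRT1}, on compact sets of controls with exponentially decaying Kolmogorov widths. Theorem~\ref{thm_quant} concerns the whole unit ball. To prove it we select a covector $\omega$ over each almost critical value $(x,\zeta)$ and show that the contact form $\langle\omega,d\zeta\rangle$ and its differential have size $\varepsilon$. We then express the volume form of $\G$ through these two forms.

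It is natural to hope that \eqref{eq_BNV}, or at least the Sard property, holds for every distribution of step 2. Indeed, \cite{BNV} asks whether the codimension is at least 3 in all equiregular manifolds. Our last result shows that this fails even for left-invariant distributions of step 2.

\begin{theorem}\label{thm_counter}
There are a connected, simply connected, nilpotent Lie group $G$ and a subspace $\hor$ of its Lie algebra $\g$, with $\hor+[\hor,\hor]=\g$, such that the abnormal set of $(G,\hor)$ contains the complement of a proper algebraic subset of $G$.
\end{theorem}

Here $\hor$ is not the first layer of a stratification, and the theorem makes no claim about Carnot groups of higher step. As in \cite{LRT2,WZ}, which build on Kupka's example \cite{Kupka}, we produce the endpoint by a digit expansion over infinitely many scales, and we let the covector depend on the endpoint. In those papers the digits come from bump functions. Here they come from the monodromy of a polynomial one-form on $\C^3$.

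\section{Preliminaries}\label{sec_prelim}
Let $G$ be a connected Lie group and let $\hor\le\g$ be a subspace that generates its Lie algebra. A control $u\in L^1([0,1],\hor)$ determines the \emph{horizontal curve} $\gamma_u$ with $\gamma_u(0)=e$ and $\gamma_u^{-1}\dot\gamma_u=u$. The \emph{endpoint map} is $F(u):=\gamma_u(1)$. The control and its curve are \emph{singular} if $d_uF$ is not onto, and the \emph{abnormal set} consists of the endpoints of singular curves. One has
\begin{equation}\label{eq_image}
\operatorname{Im}d_uF=d_eR_{\gamma_u(1)}\big(\spn\{\mathrm{Ad}_{\gamma_u(t)}Y\mid Y\in\hor,\ t\in[0,1]\}\big),
\end{equation}
where $R_g$ denotes right translation; see \cite[Section 2]{LDMOPV}.

For $\G$ as in \eqref{eq_G} we take $\hor=V$, and we write $m:=\dim L$ and $n:=r+m$. The Euclidean norm is $|\cdot|$ and the operator norm is $\|\cdot\|$; note that $\|\omega\|\le|\omega|$ on $\bw V$. With $x(t):=\int_0^tu$ we have
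\[
F(u)=(x(1),\pi z),\qquad z:=\frac12\int_0^1x\wedge\dot x\,dt=\int_0^1x\dot x^T\,dt-\frac12x(1)x(1)^T.
\]
For $\lambda=(\xi,\omega)\in V\oplus L$, an integration by parts gives
\[
\langle\lambda,d_uF(v)\rangle=\int_0^1\big\langle\xi-\omega\big(x(t)-\tfrac12x(1)\big),v(t)\big\rangle\,dt,
\]
and therefore
\begin{equation}\label{eq_norm}
\|\lambda\circ d_uF\|=\max_{t\in[0,1]}\big|\xi-\omega\big(x(t)-\tfrac12x(1)\big)\big|.
\end{equation}
Thus $u$ is singular if and only if the path $x$ lies in $K_\omega$ for some $\omega\in L\setminus\{0\}$. For paths in $K_\omega$, the pair $(x(1),z)$ ranges over all of $K_\omega\oplus\bw K_\omega$. This yields the description used in \cite{OV,BNV}:
\begin{equation}\label{eq_abn}
\abn_\G=\bigcup_{\omega\in L\setminus\{0\}}H_\omega,\qquad H_\omega:=K_\omega\oplus\pi(\bw K_\omega).
\end{equation}
In particular $\abn_\G$ is semi-algebraic. We will also use that $\bw K_\omega=\{z\in\bw V\mid\omega z=0\}$, and that $\pi(\bw K_\omega)$ is the orthogonal complement of $T_\omega$ in $L$.

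We need the following standard facts, for which we refer to \cite{BCR,vdD}.
\begin{itemize}
\item[(S1)] A semi-algebraic set has the same dimension as its closure. It has a dense, relatively open subset that is a disjoint union of finitely many relatively open, smooth, semi-algebraic manifolds. A semi-algebraic map on it is smooth on such a subset.
\item[(S2)] The image of a smooth semi-algebraic map has dimension equal to the maximal rank of its differential, and its critical values have positive codimension. If $X\to Y$ is semi-algebraic, its non-empty fibres have dimension at most $\dim X-\dim Y$, except over a subset of $Y$ of smaller dimension.
\item[(S3)] A surjective semi-algebraic map has a semi-algebraic section.
\item[(S4)] In a semi-algebraic family of sets, the number of connected components is bounded.
\end{itemize}

\section{The Sard problem in Carnot groups of step 2}

\subsection{The codimension of the abnormal set}
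The proof of Theorem~\ref{thm_exact} follows the classical computation of the dimension of a dual variety by means of the second fundamental form; see \cite[Chapter 1]{GKZ}.

\begin{proof}[Proof of Theorem~\ref{thm_exact}]
The sets $S_\omega$ form a finite partition of $L\setminus\{0\}$. On each of them $K_\omega$ and $\pi(\bw K_\omega)$ have constant dimension, so $H_\omega$ varies continuously. By (S1) and \eqref{eq_abn}, there are finitely many semi-algebraic manifolds of regular points, each open in its $S_\omega$, such that the corresponding spaces $H_\omega$ have dense union in $\abn_\G$. Hence, by (S1) and (S2), $\dim\abn_\G$ is the maximal rank of the map
\[
\Psi(\omega,x,z):=(x,\pi z),\qquad x\in K_\omega,\ z\in\bw K_\omega,
\]
whose domain is a smooth vector bundle over the regular points of each $S_\omega$.

A tangent vector $(\eta,\dot x,\dot z)$ to this bundle satisfies
\begin{equation}\label{eq_tangent}
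\eta\in\Sigma_\omega,\qquad\eta x+\omega\dot x=0,\qquad\eta z+\omega\dot z=0,
\end{equation}
and every $\eta\in\Sigma_\omega$ occurs. As $x\in K_\omega$ is arbitrary, we get $\eta K_\omega\subset\operatorname{Im}\omega=K_\omega^\perp$ for $\eta\in\Sigma_\omega$. Thus $\Sigma_\omega\subset T_\omega$ and $\exc(\omega)\ge0$. Since $S_\omega$ is a cone, we have $\omega\in D(\omega,x,z)$, so $\dft(\omega)\ge1$.

For a given $\eta\in\Sigma_\omega$, the solutions of \eqref{eq_tangent} are
\[
\dot x\in-\omega^+\eta x+K_\omega,\qquad\dot z\in-(\omega^+\eta z+z\eta\omega^+)+\bw K_\omega.
\]
The image of $d\Psi$ therefore contains $H_\omega$, which has codimension $2\rank(\omega)+\dim T_\omega$. Modulo $H_\omega$, it is the image of the linear map
\[
\Sigma_\omega\ni\eta\longmapsto\big(\omega^+\eta x,\ \pi(\omega^+\eta z+z\eta\omega^+)\big)\in(V\oplus L)/H_\omega.
\]
An element $\eta$ is in the kernel of this map if and only if $\eta x=0$ and $\omega^+\eta z+z\eta\omega^+$ is orthogonal to $T_\omega$. All the matrices involved are skew-symmetric, so transposition gives
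\[
\langle\eta',\omega^+\eta z+z\eta\omega^+\rangle=-\tr(\eta'\omega^+\eta z).
\]
The kernel is thus $D(\omega,x,z)$, and the image of $d\Psi$ has codimension
\[
2\rank(\omega)+\dim T_\omega-\dim\Sigma_\omega+\dim D(\omega,x,z).
\]
It remains to take the minimum over $(\omega,x,z)$.
\end{proof}

\subsection{Generic groups}
The next lemma is what singles out the M\'etivier groups. Its proof uses Stiefel--Whitney classes in the way that is customary for spaces of matrices of constant rank; cf.\ \cite{LY}.

\begin{lemma}\label{lem_top}
Let $k=\tilde k$ and assume that $c:=r-2k>0$. Then $m\le\binom c2+2kc+1$.
\end{lemma}

\begin{proof}
Suppose not. Since $\binom r2=\binom{2k}2+2kc+\binom c2$, the codimension of $L$ in $\bw V$ is at most $\binom{2k}2-2$. Consequently
\[
\dim(L\cap\bw\R^{2k})\ge2\qquad\text{and}\qquad\dim L'\ge2k+2,\quad\text{where }L':=L\cap\bw\R^{2k+1}.
\]
The Pfaffian is homogeneous of degree $k$ and has no non-trivial zero on $L\cap\bw\R^{2k}$, so $k$ is even.

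Each non-zero $\omega\in L'$ has rank $k$. Its kernel in $\R^{2k+1}$ is spanned by the Hodge dual of the exterior power $\omega^{\wedge k}$, which is an even function of $\omega$. The kernels therefore form a trivial line bundle on the projective space $\mathbb P(L')$. Let $\mathcal E$ be its orthogonal complement; the total Stiefel--Whitney class of $\mathcal E$ is $1$. If $\mathcal L$ is the tautological line bundle, then $\omega\otimes v\mapsto\omega v$ is an isomorphism $\mathcal L\otimes\mathcal E\to\mathcal E$. Hence
\[
\mathcal L^{\oplus(2k+1)}\cong(\mathcal L\otimes\mathcal E)\oplus\mathcal L\cong\mathcal E\oplus\mathcal L.
\]
With $a:=w_1(\mathcal L)$ we obtain $(1+a)^{2k}=1$, so $a^{2k}=0$. This is impossible because $\dim\mathbb P(L')>2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_generic}]
It is enough to treat the spaces $L$ for which $\tilde k$ has a fixed value $k$, with $c:=r-2k>0$. Set $d:=m-\binom c2$. By Lemma~\ref{lem_top} we may assume that $d\le2kc+1$.

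The 2-vectors of rank $k$ form a manifold $\mathcal A_k$ of codimension $\binom c2$, whose tangent space at $\omega$ is $(\bw K_\omega)^\perp$. Writing $\gr:=\gr(m,\bw V)$, it follows that
\[
\mathcal I:=\{(L,\omega)\in\gr\times\mathcal A_k\mid\omega\in L\}
\]
is a manifold of dimension $\dim\gr+d$. The non-empty fibres of $\mathcal I\to\gr$ are cones, so they have positive dimension. If $d\le0$, the image of this projection has positive codimension and we are done. Assume from now on that $d\ge1$.

Transposition shows that the bilinear form $q_z(\eta,\eta'):=\tr(\eta'\omega^+\eta z)$ is symmetric. Call $(L,\omega)\in\mathcal I$ \emph{good} if $\dim T_\omega=d$ and
\[
\{\eta\in T_\omega\mid\eta x=0,\ q_z(\eta,T_\omega)=0\}=\R\omega\qquad\text{for some }x\in K_\omega,\ z\in\bw K_\omega.
\]
At a good pair, $L$ is transversal to $\mathcal A_k$. Hence $\omega$ is regular, $\Sigma_\omega=T_\omega$ and $\dft(\omega)=1$, and Theorem~\ref{thm_exact} gives $\codim\abn_\G=2k+1$ if $\tilde k=k$.

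For fixed $\omega$, goodness is a Zariski open condition on the Grassmannian of the spaces $L$ that contain $\omega$. We check that it can be satisfied. Choose $x$ and $z$ with $\R x+\operatorname{Im}z=K_\omega$, and let $M:=K_\omega^\perp\wedge K_\omega$, a space of dimension $2kc$. The radical of $q_z$ on $M$ is $\{\eta\in M\mid\eta z=0\}$, and $\eta\mapsto\eta x$ is injective on this radical. Let $M'$ be spanned by $d-1$ vectors of a $q_z$-orthogonal basis of $M$. The radical of $q_z$ on $M'$ is contained in its radical on $M$. Therefore $L:=\R\omega\oplus M'\oplus\bw K_\omega$, for which $T_\omega=\R\omega\oplus M'$, gives a good pair.

The pairs that are not good thus form a semi-algebraic set of dimension less than $\dim\mathcal I$. By (S2), for $L$ outside a semi-algebraic set of positive codimension, $L\cap\mathcal A_k$ is empty or has dimension $d$, while its points that are not good form a set of smaller dimension. If $\tilde k=k$, then $L\cap\mathcal A_k$ is not empty, so it contains a good point.
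\end{proof}

\subsection{Estimate of the almost critical values}
We first reduce the problem to finite dimension. Let $E_\varepsilon$ be the set of points $(x,\pi z)\in\G$, with $x\in V$ and $z\in\bw V$, such that
\begin{equation}\label{eq_E}
|x|\le1,\quad\|z\|\le1,\quad|\omega x|\le\varepsilon,\quad\|\omega z\|\le\varepsilon\qquad\text{for some }\omega\in L\text{ with }|\omega|=1.
\end{equation}

\begin{lemma}\label{lem_reduction}
Let $0<\varepsilon\le1$.
\begin{itemize}
\item[(i)] If $\varepsilon\le1/4$, then $\abn_\G^\varepsilon\subset E_{6\varepsilon}$.
\item[(ii)] There is $c=c(r)>0$ with the following property. If $\|u\|_{L^1}\le1/2$ and $\max_t|\omega x(t)|\le\varepsilon/2$ for some unit $\omega\in L$, then $\abn_\G^\varepsilon$ contains the Euclidean ball with centre $F(u)$ and radius $c\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\|u\|_{L^1}\le1$ and let $\lambda=(\xi,\omega)$ be a unit covector for which \eqref{eq_norm} is at most $\varepsilon$. Comparing with $t=0$ we find $|\omega x(t)|\le2\varepsilon$ and $|\xi|\le\varepsilon+|\omega|/2$. The second inequality forces $|\omega|\ge1/2$. After normalizing $\omega$ we have $|\omega x(t)|\le4\varepsilon$ for all $t$, and so
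\[
\|\omega z\|=\Big\|\int_0^1(\omega x)\dot x^T\,dt-\frac12(\omega x(1))x(1)^T\Big\|\le6\varepsilon.
\]
The bounds $|x(1)|\le1$ and $\|z\|\le1$ are clear.

(ii) Given a point of the ball, prolong the path $x$ by a segment of length at most $c\varepsilon$, so as to match the component in $V$. The remaining error in $L$ has norm at most $2c\varepsilon$. We remove it one matrix entry at a time, by running $\lceil1/\varepsilon\rceil$ times around a circle through the current point, parallel to the corresponding coordinate plane. These circles have radius $O(\sqrt c\,\varepsilon)$, and their total length is $O(r^2\sqrt c)$. For small $c$, the new path has length at most $1$ and satisfies $|\omega x(t)|\le\varepsilon$. Reparametrize it on $[0,1]$. By \eqref{eq_norm}, applied to the normalization of $(-\frac12\omega x(1),\omega)$, its control is $\varepsilon$-singular.
\end{proof}

\begin{proposition}\label{prop_volume}
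For all $\varepsilon>0$ one has $\vol(E_\varepsilon)\le C(r)\,\varepsilon\prod_{i=1}^l\big(\varepsilon/(\varepsilon+\delta_i)\big)^2$.
\end{proposition}

\begin{proof}
In this proof $C$ denotes constants that depend only on $r$.

\emph{Step 1: a dyadic decomposition.} For $(x,\zeta)\in E_\varepsilon$, choose $\omega$ and $z$ as in \eqref{eq_E} with $\pi z=\zeta$, and choose an orthogonal matrix $O$ with
\[
\omega=O\tilde\omega O^T,\qquad\tilde\omega=\sum_{i=1}^l\sigma_i\,e_{2i-1}\wedge e_{2i},\qquad\sigma_i=\sigma_i(\omega).
\]
By (S3) these choices can be made semi-algebraic jointly in $(L,\varepsilon,x,\zeta)$. For fixed $L$ and $\varepsilon$, they are smooth on an open set $U\subset\G$ such that $U\subset E_\varepsilon$ and $\vol(E_\varepsilon\setminus U)=0$. All differential forms below live on $U$. For an $l$-tuple $\nu$ of non-negative integers put
\[
U_\nu:=\{(x,\zeta)\in U\mid2^{\nu_i}\le1+\sigma_i/\varepsilon<2^{\nu_i+1}\text{ for }i=1,\dots,l\}.
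\]
We will prove that
\begin{equation}\label{eq_piece}
\vol(U_\nu)\le C\varepsilon\prod_{i=1}^l4^{-\nu_i}.
\end{equation}
The sets $U_\nu$ cover $U$, and $U_\nu$ is empty unless $2^{\nu_i+1}>1+\delta_i/\varepsilon$ for all $i$. The proposition then follows from \eqref{eq_piece} by summing geometric series.

\emph{Step 2: the contact form.} Fix $\nu$. Let $\theta:=\langle\omega,d\zeta\rangle$, which equals $\langle\omega,dz\rangle$ because $\omega\in L$. Put $\tilde z:=O^TzO$ and $z_i:=\tilde z_{2i-1,2i}$. From $O^T(dz)O=d\tilde z+[O^TdO,\tilde z]$ we get
\[
\theta=\sum_{i=1}^l\sigma_i\,dz_i+\big\langle[\tilde z,\tilde\omega],O^TdO\big\rangle,
\]
where the brackets are matrix commutators. In other words,
\begin{equation}\label{eq_theta}
\theta=\varepsilon\sum_af_a\,dg_a,\qquad d\theta=\varepsilon\sum_adf_a\wedge dg_a\qquad\text{on }U.
\end{equation}
Here $(f_a,g_a)$ runs over the pairs $(2^{-\nu_i}\sigma_i/\varepsilon,\,2^{\nu_i}z_i)$ and over the pairs of corresponding entries of $O[\tilde z,\tilde\omega]/(2\varepsilon)$ and $O$. By \eqref{eq_E} we have $\|\tilde\omega\tilde z\|=\|\tilde z\tilde\omega\|\le\varepsilon$, whence $|\sigma_iz_i|\le\varepsilon$; moreover $|z_i|\le1$. It follows that $|f_a|\le2$ and $|g_a|\le2$ on $U_\nu$.

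\emph{Step 3: the volume form.} Set $A:=I+\omega/\varepsilon$ and $y:=Ax$. On $U_\nu$ we have
\begin{equation}\label{eq_det}
|y|\le2,\qquad\det A=\prod_{i=1}^l(1+\sigma_i^2/\varepsilon^2)\ge2^{-l}\prod_{i=1}^l4^{\nu_i}.
\end{equation}
Let $\mathcal F$ be the list made of the functions $f_a$, $g_a$ and the entries of $y$ and $\zeta$. It has at most $C$ members, each bounded by $C$ on $U_\nu$. We say that a form is \emph{controlled} if, at each point of $U_\nu$, it is a linear combination of wedge products of differentials of members of $\mathcal F$, with coefficients bounded by $C$. Let $\Omega$ be the volume form of $\G$. We claim that
\begin{equation}\label{eq_claim}
\varepsilon^{-1}(\det A)\,\Omega\quad\text{is controlled.}
\end{equation}

Fix a point of $U_\nu$, and take an orthonormal basis of $L$ whose last vector is the value of $\omega$ there. Denote by $\omega_b$ and $\zeta_b$ the coordinates of $\omega$ and $\zeta$ in this basis. Since $|\omega|\equiv1$, at the chosen point
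\[
d\omega_m=0,\qquad\theta=d\zeta_m,\qquad d\theta=\sum_{b<m}d\omega_b\wedge d\zeta_b.
\]
Let $J\subset\{1,\dots,m-1\}$ have $j$ elements, and let $J'$ be its complement in $\{1,\dots,m-1\}$. In multi-index notation,
\begin{equation}\label{eq_key}
d\omega_J\wedge d\zeta_1\wedge\dots\wedge d\zeta_m=\pm\frac1{j!}\,\theta\wedge(d\theta)^j\wedge d\zeta_{J'},
\end{equation}
because $d\zeta_{J'}$ annihilates every term of $(d\theta)^j$ except the one indexed by $J$. By \eqref{eq_theta}, the form \eqref{eq_key} is $\varepsilon^{j+1}$ times a controlled form.

On the other hand $A\,dx=dy-\varepsilon^{-1}(d\omega)x$, so that
\[
(\det A)\,\Omega=\pm\bigwedge_{i=1}^r\Big(dy_i-\varepsilon^{-1}\big((d\omega)x\big)_i\Big)\wedge d\zeta_1\wedge\dots\wedge d\zeta_m.
\]
Expand the right-hand side and recall that $|x|\le1$. Each non-zero term is the product of $\varepsilon^{-j}$, a bounded coefficient, $r-j$ of the forms $dy_i$, and a form \eqref{eq_key} with $|J|=j$. This proves \eqref{eq_claim}.

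\emph{Step 4: integration.} Let $\varphi=(\varphi_1,\dots,\varphi_n)$ have its components in $\mathcal F$. Up to multiplying the components by non-zero constants, $\varphi$ belongs to one of finitely many semi-algebraic families of maps with parameters $(L,\varepsilon)$. By (S4), each fibre of $\varphi$ has at most $C$ isolated points, independently of $L$, $\varepsilon$ and $\nu$. Since $\varphi$ is bounded by $C$ on $U_\nu$, the area formula gives
\[
\int_{U_\nu}|d\varphi_1\wedge\dots\wedge d\varphi_n|\le C.
\]
Together with \eqref{eq_claim}, this yields $\int_{U_\nu}\det A\le C\varepsilon$. Now \eqref{eq_piece} follows from \eqref{eq_det}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_quant}]
For $\varepsilon\le1/4$, estimate \eqref{eq_quant} follows from Lemma~\ref{lem_reduction}(i) and Proposition~\ref{prop_volume}. For $\varepsilon>1/4$ it holds because $\delta_i\le1$ and $|F(u)|\le2$ on the unit ball. As $\delta_i>0$ for $i\le\tilde k$, it implies the upper bound in \eqref{eq_twosided}.

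Let $d:=\dim\abn_\G$, and let $B$ be the set of endpoints of singular curves of length at most $1/2$. Countably many dilations $(x,\zeta)\mapsto(jx,j^2\zeta)$ of $B$ cover $\abn_\G$, so $B$ has positive $d$-dimensional Hausdorff content. The $c\varepsilon$-neighbourhood of $B$ therefore has volume at least $c_\G\varepsilon^{n-d}$. By Lemma~\ref{lem_reduction}(ii) it is contained in $\abn_\G^\varepsilon$.
\end{proof}

We end this section with three examples.

\begin{example}\label{ex_met}
In a M\'etivier group $K_\omega=\{0\}$ and $T_\omega=\Sigma_\omega=D(\omega,0,0)=L$. The excess is $0$, the defect is $m$ and the codimension is $r+m$. For the group of \cite[Example 3.6]{BNV} this gives $4+0+2=6$.
\end{example}

\begin{example}\label{ex_double}
The group of \cite[Example 3.7]{BNV} has $r=4$ and $L=\spn\{\omega_1,\omega_2\}$, where
\[
\omega_1=e_1\wedge e_2,\qquad\omega_2=e_1\wedge e_4+e_2\wedge e_3.
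\]
Only the non-zero multiples of $\omega_1$ have rank 1. We have $T_{\omega_1}=L$ and $\Sigma_{\omega_1}=\R\omega_1$, so the codimension is $2+1+1=4$. Nevertheless $\vol(\abn_\G^\varepsilon)$ has order exactly $\varepsilon^3$.

The upper bound is given by Theorem~\ref{thm_quant}. For the lower bound, the identity
\[
\omega_1+s\omega_2=(e_1-se_3)\wedge(e_2+se_4)+s^2e_3\wedge e_4
\]
shows that, for $0<s\le\sqrt\varepsilon$, Lemma~\ref{lem_reduction}(ii) applies to all paths of length at most $1/2$ in $\spn\{e_3+se_1,e_4-se_2\}$. With $\zeta_j:=\langle\zeta,\omega_j\rangle$, the endpoints of these paths include the points
\[
x=(sa,-sb,a,b),\qquad(\zeta_1,\zeta_2)=(-s^2h,2sh),
\]
where $a,b,h$ range over a fixed small interval of positive numbers. The coordinates $(x_2,x_3,x_4,\zeta_2)$ of these points fill a set whose measure is at least a constant times $\varepsilon$. By the lemma, each of $x_1$ and $\zeta_1$ can then be varied over an interval of length $c\varepsilon$.
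\end{example}

\begin{example}\label{ex_star}
Let $m>k\ge1$. Consider the group with first layer spanned by $X_i,Y_{ij}$ and second layer spanned by $Z_j$, for $1\le i\le k$ and $1\le j\le m$, whose only non-zero brackets are $[X_i,Y_{ij}]=Z_j$. Every non-zero $\omega\in L\cong\R^m$ has rank $k$. The space $K_\omega$ consists of the vectors $\sum y_{ij}Y_{ij}$ such that the matrix $(y_{ij})$ annihilates $\omega$. By \eqref{eq_abn}, $\abn_\G=\spn\{Y_{ij}\}$ has codimension $k+m$, which can be any integer not smaller than $2k+1$. Here the excess is $0$ and the defect is $m-k$, although non-proportional elements of $L$ have different kernels.
\end{example}

\section{The Sard problem for left-invariant distributions of step 2}

\subsection{A polynomial one-form}
In this section vector spaces, polynomials and differential forms are complex, while paths are parametrized by a real variable.

\begin{proposition}\label{prop_form}
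Let $Z\ne\{0\}$ be a finite-dimensional vector space and let $z_0\in Z$. There are a $Z$-valued polynomial one-form $\beta$ on $\C^3$ that vanishes at $0$, a polynomial $\tau\colon\C^3\to\C$ and a non-empty Zariski open set $\mathcal O\subset\C^3$ with the following property. Suppose that $\bar w\in\mathcal O$, $\xi\in Z^*$ and $z\in Z$ satisfy
\begin{equation}\label{eq_hyp}
\xi(z_0)\ne0,\qquad\xi\big(z-\tau(\bar w)z_0\big)=0.
\end{equation}
Then there is a Lipschitz path $w\colon[0,1]\to\C^3$ from $0$ to $\bar w$ such that
\begin{equation}\label{eq_char}
\int_w\beta=z\qquad\text{and}\qquad\xi\big(d\beta(\dot w,\cdot)\big)=0\quad\text{a.e.}
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the form.} Let $z_1,\dots,z_N$ be a basis of $Z$ over $\R$, and let $P(q):=\prod_{j=1}^N(q-j)$. Write $q^{i}:=e^{i\log q}$, where $i$ is the imaginary unit. By interpolation there is a $Z$-valued polynomial $f$ of degree less than $N$ such that, for the principal branch,
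\begin{equation}\label{eq_res}
2\pi i\operatorname*{Res}_{q=j}\frac{q^if(q)}{P(q)}=z_j,\qquad j=1,\dots,N.
\end{equation}
Use coordinates $(a,b,y)$ on $\C^3$, and put $q:=b/a$, $p:=N+3$ and $\mathcal O:=\{a\ne0,\ qP(q)\ne0\}$. On $\mathcal O$ define
\[
\tau:=y\,a^{p-1}qP(q),\qquad\alpha:=p\,\frac{da}a+\Big(\frac{P'(q)}{P(q)}-\frac iq\Big)dq,\qquad\beta:=z_0\,\tau\alpha+a^pf(q)\,dq.
\]
We have $dq=(db-q\,da)/a$, and $a^{N+1}q^j$ is a polynomial for $0\le j\le N+1$. Hence $\tau$ is a polynomial, and the coefficients of $\beta$ are homogeneous polynomials of degree $p-1$. Since $\alpha$ is closed and $d(a^p)\wedge dq=a^p\alpha\wedge dq$,
\begin{equation}\label{eq_dbeta}
d\beta=\big(z_0\,d\tau-a^pf(q)\,dq\big)\wedge\alpha.
\end{equation}

\emph{Step 2: lifting paths.} We build the path backwards, starting from $\bar w$. Any piecewise smooth path $q(t)$ in $\C\setminus\{0,1,\dots,N\}$ that starts at $q(\bar w)$ has a lift to $\mathcal O$, defined as follows. The linear equation $\alpha(\dot w)=0$ determines $a(t)\neq0$ from $a(\bar w)$, and we set $b:=aq$. Thus $a^p$ is a constant multiple of $q^i/P(q)$, continued along the path. We then define $y$ by
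\[
\tau(w(t))=\frac{\xi(R(t))}{\xi(z_0)},\qquad\text{where }R(t):=z+\int_0^ta^pf(q)\dot q.
\]
By \eqref{eq_hyp} the lift starts at $\bar w$. By \eqref{eq_dbeta} it satisfies $\xi(d\beta(\dot w,\cdot))=0$, and clearly $\beta(\dot w)=\dot R$. It is therefore enough to choose $q(t)$, for $0\le t<\infty$, so that the lift has finite length, $w(t)\to0$ and $R(t)\to0$. The reversed lift, parametrized with constant speed, will then satisfy \eqref{eq_char}.

\emph{Step 3: the digits.} First move $q$ to the base point $1/2$. Let $\ell_0$ be the circle $|q|=1/2$, run counterclockwise. For $1\le j\le N$, fix a smooth loop $\ell_j$ based at $1/2$ in $\C\setminus((-\infty,0]\cup\{1,\dots,N\})$, with winding number one around $j$ and zero around the other punctures.

Whenever $q$ is at the base point, define $\kappa\ne0$ by $a^p=\kappa q^i/P(q)$, using the principal branch. By \eqref{eq_res}, the loops act on the pair $(\kappa,R/\kappa)$ by
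\[
\ell_j^{\pm1}\colon(\kappa,v)\mapsto(\kappa,\,v\pm z_j)\quad(j\ge1),\qquad\ell_0\colon(\kappa,v)\mapsto\big(e^{-2\pi}\kappa,\ e^{2\pi}(v+z_*)\big),
\]
where $z_*:=\int_{\ell_0}q^if(q)P(q)^{-1}dq$ is a fixed vector.

We proceed in rounds. In each round we use the loops $\ell_1^{\pm1},\dots,\ell_N^{\pm1}$, as few as possible, to bring $R/\kappa$ into the bounded set $\sum_j[0,1)z_j$, and then we run once along $\ell_0$. From the second round on, both $R/\kappa$ and the number of loops per round are uniformly bounded. Along a loop that starts with the value $\kappa$ we have
\[
a^p=\frac{\kappa q^i}{P(q)},\qquad b=aq,\qquad y=\frac{a\,\xi(R/\kappa)}{\xi(z_0)\,q^{1+i}}.
\]
Only finitely many different loops are used, so on the lift of such a loop $|w|$ and the length are $O(|\kappa|^{1/p})$, while $R=O(|\kappa|)$. Each round multiplies $\kappa$ by $e^{-2\pi}$. Hence the total length is finite, $w\to0$ and $R\to0$.
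\end{proof}

\subsection{The group}
Let $Y:=\C^7$, with basis $E_0,\dots,E_6$. Apply Proposition~\ref{prop_form} to $Z:=\bw Y$ and $z_0:=E_0\wedge E_6$. Denote by $\mathcal P_j$ the polynomials on $\C^3$ of degree at most $j$, and fix $D\ge1$ such that the coefficients of $\beta$ have degree at most $2D$. Define
\[
\g:=\{\partial_v\mid v\in\C^3\}\oplus(\mathcal P_D\otimes Y)\oplus(\mathcal P_{2D}\otimes Z).
\]
For $\phi,\phi'\in\mathcal P_D\otimes Y$ and $\Phi\in\mathcal P_{2D}\otimes Z$, the only non-trivial brackets are
\[
[\partial_v,\phi]=\partial_v\phi,\qquad[\partial_v,\Phi]=\partial_v\Phi,\qquad[\phi,\phi']=\phi\wedge\phi'.
\]
This is a nilpotent Lie algebra. We regard it as a real one, and we let $G$ be the corresponding simply connected group. Each element of $G$ can be written uniquely as $\exp(\phi+\Phi)\exp(\partial_w)$, and $\mathrm{Ad}_{\exp(\partial_w)}$ acts on polynomials by $\phi\mapsto\phi(\cdot+w)$. Put
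\[
\hor:=\{\partial_v+\beta(v)\mid v\in\C^3\}\oplus(\mathcal P_D\otimes Y),
\]
where $\beta(v)$ is the polynomial $w\mapsto\beta_w(v)$. The brackets of $\mathcal P_D\otimes Y$ with itself span $\mathcal P_{2D}\otimes Z$, so $\hor+[\hor,\hor]=\g$.

\begin{proof}[Proof of Theorem~\ref{thm_counter}]
\emph{Step 1: the covector.} To a point $g=\exp(\phi+\Phi)\exp(\partial_{\bar w})$ we associate the vector $x:=\phi(0)\in Y$, the covector $\xi_1:=x_1E_0^*-x_0E_1^*$, which annihilates $x$, and the 2-vectors
\[
B_j:=\partial_{e_j}\Phi(0)-\beta_{\bar w}(e_j)\quad(j=1,2,3),\qquad B_4:=\Phi(0)-\tau(\bar w)z_0.
\]
Write $\iota$ for contraction. Consider the points $g$ such that $\bar w\in\mathcal O$ and the six vectors
\[
x,\quad\iota_{\xi_1}B_1,\quad\dots,\quad\iota_{\xi_1}B_4,\quad\iota_{\xi_1}z_0
\]
are linearly independent. They form a Zariski open subset of $G$. This subset is not empty, because for any $\bar w$ we can arrange that $x=E_1$ and $B_j=E_0\wedge E_{j+1}$. We show that each of its points $g$ is the endpoint of a singular curve.

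Choose $\xi_2\in Y^*$ that vanishes on the first five vectors but not on the sixth, and let $\xi:=\xi_1\wedge\xi_2\in Z^*$. Then
\begin{equation}\label{eq_xi}
x\in K:=\ker\xi_1\cap\ker\xi_2,\qquad\xi(B_1)=\dots=\xi(B_4)=0,\qquad\xi(z_0)\ne0.
\end{equation}
Define the complex-linear functional $\lambda(\partial_v+\phi'+\Phi'):=\xi(\Phi'(0))$ on $\g$. Its real part is non-zero, and $\lambda(\hor)=0$ since $\beta_0=0$. By \eqref{eq_image}, it suffices to join $e$ to $g$ by a horizontal curve $\Gamma$ such that $\lambda(\mathrm{Ad}_{\Gamma(t)}\hor)=0$ for all $t$.

\emph{Step 2: the last arc.} By \eqref{eq_xi}, Proposition~\ref{prop_form} applies with $z=\Phi(0)$. Let $w$ be the resulting path, and set
\[
\gamma(t):=\exp(\Phi_t)\exp(\partial_{w(t)}),\qquad\Phi_t:=\int_0^t\beta_{\,\cdot\,+w(s)}(\dot w(s))\,ds\in\mathcal P_{2D}\otimes Z.
\]
Then $\gamma^{-1}\dot\gamma=\partial_{\dot w}+\beta(\dot w)$, so $\gamma$ is horizontal. The map $\mathrm{Ad}_{\gamma(t)}$ preserves $\mathcal P_D\otimes Y\subset\ker\lambda$. Moreover
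\begin{equation}\label{eq_Ad}
\lambda\big(\mathrm{Ad}_{\gamma(t)}(\partial_v+\beta(v))\big)=\xi\big(\beta_{w(t)}(v)-\partial_v\Phi_t(0)\big)=0.
\end{equation}
Indeed, the middle term vanishes at $t=0$, and its derivative is $\xi(d\beta(\dot w,v))$, which is zero by \eqref{eq_char}. Thus $\lambda(\mathrm{Ad}_{\gamma(t)}\hor)=0$ for all $t$.

We can write $g=h\gamma(1)$, where $h:=\exp(\phi+\Psi)$ and $\Psi:=\Phi-\Phi_1$. By \eqref{eq_char}, \eqref{eq_xi} and \eqref{eq_Ad} at $t=1$,
\begin{equation}\label{eq_Psi}
\Psi(0)=0,\qquad\xi(\partial_v\Psi(0))=0\quad\text{for all }v\in\C^3.
\end{equation}

\emph{Step 3: the first arc.} Let $\mathfrak k:=\{\psi\in\mathcal P_D\otimes Y\mid\psi(0)\in K\}\subset\hor$, and let $H:=\exp(\mathfrak k\oplus[\mathfrak k,\mathfrak k])$ be the subgroup that it generates. For $\psi\in\mathfrak k$ we have $\lambda\circ\mathrm{ad}_\psi=0$. Hence $\lambda$ is invariant under $\mathrm{Ad}_H$.

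We claim that $h\in H$. First, $\phi\in\mathfrak k$ by \eqref{eq_xi}. Next, a monomial of degree between $2$ and $2D$ is a product of two monomials of degrees between $1$ and $D$. So the terms of $\Psi$ of degree at least $2$ belong to $[\mathfrak k,\mathfrak k]$. By \eqref{eq_Psi}, $\Psi$ has no constant term, and its linear part takes values in $\ker\xi=K\wedge Y$. This part is therefore a sum of brackets of constants in $K$ with linear maps into $Y$, so it lies in $[\mathfrak k,\mathfrak k]$ as well. The claim is proved.

Since $\mathfrak k$ generates the Lie algebra of $H$, a horizontal curve inside $H$ joins $e$ to $h$. Let $\Gamma$ be its concatenation with $t\mapsto h\gamma(t)$, so that $\Gamma$ ends at $g$. On the first arc $\lambda\circ\mathrm{Ad}_\Gamma=\lambda$, and on the second $\lambda\circ\mathrm{Ad}_{h\gamma(t)}=\lambda\circ\mathrm{Ad}_{\gamma(t)}$. Both functionals vanish on $\hor$, so $\Gamma$ is singular.
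\end{proof}

\end{document}
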